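# Deterministic Truthful Auctions: Nothing Beyond the Grand Bundle

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study combinatorial auctions in which every bidder has a submodular valuation and may also attach a premium to winning all $m$ items. For every fixed number $n$ of bidders and every $\delta>0$, we prove that a deterministic truthful mechanism with approximation ratio $n-\delta$ needs $2^{\Omega(m)}$ communication. Selling everything as one bundle, which gives ratio $n$, is therefore optimal. When $n$ may grow with $m$, polynomial communication forces a ratio of $\Omega((m/\log^2 m)^{1/5})$. Randomized truthful mechanisms achieve $\mathrm{poly}(\log\log m)$ in the same domain, so determinism costs a polynomial factor. The lower bounds hold even in a subdomain where a one-round algorithm achieves $1+1/m$. They apply to ex-post Nash implementation and make no structural assumption on the mechanism.

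# 1 Introduction

**Background**

In a combinatorial auction, the VCG mechanism maximizes welfare truthfully but usually needs exponential communication. Approximation algorithms communicate little but are usually not truthful. Algorithmic mechanism design asks how much is lost when both properties are required. For submodular bidders, a greedy algorithm gives a 2-approximation [10]. Randomized truthful mechanisms give $O((\log\log m)^2)$ [1], recently improved to $O(\log\log m)$ [17]. The best published deterministic truthful mechanism is of the VCG family and gives only $O(\sqrt{m/\log m})$ [13].

To show that such a gap is necessary, one must rule out mechanisms outside the VCG family. One approach is to extend Roberts' characterization [15] to auctions [9]. Dobzinski and Nisan [5] found that multi-unit auctions do admit good non-VCG mechanisms. They went on to prove that efficient *scalable* mechanisms cannot beat ratio 2, although algorithms achieve $1+\epsilon$. A second approach is Dobzinski's taxation complexity [4], which limits the number of menus that an efficient mechanism can present. It has produced constant-factor separations for two XOS bidders [2], and for three bidders who are each subadditive or single-minded [16]. The latter paper asks for super-constant lower bounds with more bidders.

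Polynomial gaps are known in other settings: for public projects [11], for value queries and computational complexity [8], and for the stronger requirement that truthfulness be a dominant strategy in the communication protocol itself [7, 12]. None of these bounds covers auctions with the standard notion of truthfulness and arbitrary communication.

**Auctions with a Premium**

Each of our bidders has a submodular valuation, plus a nonnegative *premium* that he enjoys only if he receives every item. An example is a firm that values licenses as substitutes but would pay extra for a monopoly. We call this domain $\mathcal S$. A valuation in $\mathcal S$ departs from submodularity in at most one of its $2^m$ values. Algorithms and randomized mechanisms handle the premium easily, since they can treat the grand bundle as a separate case.

Our lower bound needs only a subdomain $\mathcal N$, in which the submodular part is within a factor $1+1/m$ of an additive or a unit-demand valuation. On $\mathcal N$, a one-round algorithm achieves ratio $1+1/m$. If the factor $1+1/m$ were replaced by 1, VCG itself would be efficient.

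**Our Results**

A second-price auction for the grand bundle is truthful and has ratio $n$. We show that it cannot be improved.

**Theorem:** Fix $n\ge2$ and $\delta>0$. Every deterministic truthful $(n-\delta)$-approximation mechanism for $n$ bidders in $\mathcal N$ requires $2^{\Omega(m)}$ communication.

The proof allows $n$ to be polynomial in $m$, which gives the following separation.

**Theorem:** With $n\ge m^{1/5}$ bidders in $\mathcal S$, every deterministic truthful mechanism that uses $2^{o(m^{1/5})}$ communication has ratio $\Omega((m/\log^2m)^{1/5})$. In the same domain, polynomial communication suffices for a non-truthful 2-approximation and for a universally truthful $O((\log\log m)^2)$-approximation.

Randomized truthful auctions therefore cannot in general be derandomized without a polynomial loss. The earlier separations [2, 16] concern two or three bidders, where the grand-bundle auction already has a constant ratio.

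As in [5], we study payments and use the approximation guarantee along the way. We do not, however, characterize the mechanism on all inputs. We fix the submodular parts and raise the premiums as far as possible while nobody receives the grand bundle. We call the largest total premium the *potential*, and the resulting allocation *critical*. Our main technical result describes this allocation.

**Theorem (informal):** Let a truthful mechanism with a nontrivial ratio use $c$ bits, and let the valuations be random and slightly noisy. With constant probability, for every two winners Alice and Bob in the critical allocation, Bob's bundle belongs to a list of $(c+1)m^{O(n)}$ bundles that does not depend on Alice's valuation.

The reason is that each winner can estimate the potential from her own valuation and her menus. The potential responds to Bob's value for the bundle he wins, so Alice's menus must carry information about that value. They have short descriptions, so they can do this for only a few bundles. Finally, winners who cannot adapt to one another do no better than a fixed partition of the items.

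The theorem can be viewed as a many-bidder counterpart of Dobzinski's reduction from two-bidder mechanisms to simultaneous protocols [4]. We borrow two tools: his bound on the number of menus, which we adapt to our domain, and correlation rounding [3, 14]. The value of the grand bundle is also varied as a separate parameter in [12], for a different argument that relies on dominant strategies.

Our proof needs the same bidder to have both a submodular part and a premium. It gives no new bound for purely submodular bidders, nor for general valuations, where algorithms already lose nearly $\sqrt m$. The best deterministic exponent for $\mathcal S$ remains open between $1/5$ and $1/2$.

**Organization**

Section 2 gives the model and the facts we need about menus. Section 3 states the formal theorem and describes the hard instances. Section 4 proves the list theorem, and Section 5 derives the lower bound. Supporting proofs appear in the appendices.

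# 2 Preliminaries

**The Setting**

There are $n$ bidders and a set $M$ of $m$ items. A valuation is a monotone function $v:2^M\to\mathbb R_+$ with $v(\emptyset)=0$. It is *submodular* if $v(S+j)+v(S+k)\ge v(S)+v(S+j+k)$ for all distinct $j,k\notin S$. It is *unit-demand* if $v(S)=\max_{j\in S}v(\{j\})$. A bundle is *proper* if it is neither $\emptyset$ nor $M$.

An allocation consists of disjoint bundles $x_1,\dots,x_n$, and its welfare is $\sum_iv_i(x_i)$. An $\alpha$-approximation always obtains at least a $1/\alpha$ fraction of the optimal welfare.

**Definition 2.1** *For a valuation $f$ and $\beta\ge0$, let $f^\beta$ be $f$ with $\beta$ added to the value of $M$. The domain $\mathcal S$ consists of all $f^\beta$ with $f$ submodular. The subdomain $\mathcal N$ requires in addition that $u\le f\le(1+1/m)u$ for some additive or unit-demand $u$, and that $u$, $f$ and $f^\beta$ take integer values below $4^m$.*

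The following upper bounds are proved in Appendix A. As usual, their communication may depend polynomially on the number of bits per value.

**Proposition 2.2** *Each of the following can be achieved with polynomial communication:*

1. *A non-truthful 2-approximation on $\mathcal S$, and a one-round $(1+1/m)$-approximation on $\mathcal N$.*
2. *A universally truthful $O((\log\log m)^2)$-approximation on $\mathcal S$.*
3. *A deterministic truthful $\min\{n,O(\sqrt m)\}$-approximation on $\mathcal S$.*

**Truthfulness**

A deterministic mechanism is an allocation rule $A$ together with payment functions $p_i$. It is *truthful* if for all $i,v_i,v_i',v_{-i}$,
$$v_i(A_i(v_i,v_{-i}))-p_i(v_i,v_{-i})\ \ge\ v_i(A_i(v_i',v_{-i}))-p_i(v_i',v_{-i}).$$
A universally truthful mechanism is a distribution over such mechanisms. We assume neither individual rationality nor nonnegative payments. A mechanism on a larger domain restricts to one on $\mathcal N$, so from now on the domain is $\mathcal N$.

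Given $v_{-i}$, define the price of a bundle $S$ by
$$P(S)=\min\{p_i(v_i,v_{-i}): A_i(v_i,v_{-i})\supseteq S\}-p_i(0,v_{-i}),$$
where $\min\emptyset=\infty$. The function $P$ is monotone. Truthfulness gives $P(\emptyset)=0$, and it implies that bidder $i$ receives a bundle maximizing $v_i(S)-P(S)$. This is the taxation principle.

Fix a positive integer $Z$ with $(m+1)Z<2^m$. The *menu* presented by $v_{-i}$ is the function $Q(S)=\min\{\lfloor P(S)\rfloor,Z\}$.

**Proposition 2.3** *If all values of $v_i$ are below $Z$, then bidder $i$ receives a bundle maximizing $v_i(S)-Q(S)$.*

**Communication**

A mechanism *uses $c$ bits* if $A$ is computed by a deterministic blackboard protocol with at most $2^c$ transcripts. The payments need not be computed. The next proposition adapts a theorem of [4] to $\mathcal N$. It and Proposition 2.3 are proved in Appendix A.

**Proposition 2.4 (few menus)** *A truthful mechanism that uses $c$ bits presents at most $2^{Z(c+1)}$ different menus to each bidder.*

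# 3 The Hard Instances

The rest of the paper proves the following statement.

**Theorem 3.1** *There is an absolute constant $C$ such that the following holds. Let $n\ge2$, $0<\epsilon<1/10$, and $m/\ln m\ge Cn^5\epsilon^{-6}\ln(n/\epsilon)$. If a deterministic truthful $(1-10\epsilon)n$-approximation mechanism on $\mathcal N$ uses $c$ bits, then*
$$\ln(c+1)\ \ge\ \frac{\epsilon^6m}{2n^4\ln(n/\epsilon)}.$$

Fix such a mechanism. We take $C$ large enough for the numerical inequalities below. Set $\rho=\epsilon/n$ and
$$\Delta=m^{10},\quad K=m^{12},\quad G=m^{14},\quad U=m^{16},\quad W=m^{18},\quad B=m^{20},\quad Z=2B.$$

**Definition 3.2** *The type of bidder $i$ is $t_i=(T_i,g_i)$. The set $T_i$ contains each item with probability $\rho$. For each proper $S$, the noise $g_i(S)$ is a geometric variable with $\Pr[g_i(S)\ge k]=e^{-k/K}$ for $k=0,1,\dots$. All these choices are independent, and $g_i(\emptyset)=g_i(M)=0$. The type defines the valuation*
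$$f_i(S)=W|S\cap T_i|+U|S|+G|S|(m-|S|)+\min\{g_i(S),G\}.$$

The first term carries almost all the welfare. The second keeps $f_i$ close to additive, and the third keeps it submodular despite the noise.

Call a profile $t$ *typical* if:

- all noise values are at most $G$;
- $|T_i|\le(1+\epsilon)\rho m$ for every $i$;
- $|\bigcup_iT_i|\ge(1-\epsilon)n\rho m$.

**Lemma 3.3** *For $\beta\in\{0,\dots,B\}$, the valuation $f_i^\beta$ belongs to $\mathcal N$ and has values below $Z$. Every allocation $x$ satisfies*
$$0\le\sum_if_i(x_i)-W\sum_i|x_i\cap T_i|\le W.$$
*A random profile is typical with probability at least $3/4$.*

The proof is in Appendix B. We now add the premiums. Let $\mathcal B=\{0,\dots,B\}^n$, and write $|\beta|=\sum_i\beta_i$ for $\beta\in\mathcal B$. Given $t$, call $\beta$ *shared* if nobody receives $M$ on the input $(f_1^{\beta_1},\dots,f_n^{\beta_n})$.

**Lemma 3.4** *If $t$ is typical, then $\beta=0$ is shared. Moreover, if $\beta$ is shared and $x$ is the resulting allocation, then $\beta_i\le B/2$ for all $i$, and*
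$$\sum_i|x_i\cap T_i|\ge(1+8\epsilon)\rho m.\tag{1}$$

**Proof:** For every $\beta$, the optimum is at least $W(1-\epsilon)n\rho m$. The mechanism therefore obtains at least $W\rho m(1-\epsilon)/(1-10\epsilon)\ge W(1+9\epsilon)\rho m$.

Note that $\epsilon\rho m\ge1$. At $\beta=0$, giving $M$ to bidder $i$ yields at most $W(|T_i|+1)\le W(1+2\epsilon)\rho m$, which is too little. So $\beta=0$ is shared.

If $\beta$ is shared, no premium is collected, and Lemma 3.3 gives (1). The welfare is then at most $W(m+1)$, while the optimum is at least $\beta_i$. Hence $\beta_i\le nW(m+1)\le B/2$. □

**Definition 3.5** *For typical $t$, the potential $\Phi(t)$ is the maximum of $|\beta|$ over all shared $\beta\in\mathcal B$. Let $\beta^*(t)$ be the lexicographically first maximizer. The critical allocation $x(t)$ is the output at $\beta^*(t)$, and the winners are the bidders with $x_i(t)\ne\emptyset$.*

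Observe that every winner receives a proper bundle.

# 4 Characterizing the Winners' Bundles

In this section we show that the winners can hardly adapt to one another. Let
$$R=(c+1)m^{21n}.$$

**Theorem 4.1 (short lists)** *For all distinct bidders $a,b$ there are lists $L_{ab}(t_{-a})$, each of at most $4mR$ bundles, with the following property. With probability at least $1/2$, the profile $t$ is typical and $x_b(t)\in L_{ab}(t_{-a})$ for all distinct winners $a,b$.*

The proof has four steps. Subsection 4.1 shows that the potential places a ceiling on each bidder's valuation, and that a winner's bundle nearly reaches this ceiling. Subsection 4.2 shows that noise rarely comes close to a fixed ceiling without crossing it. Subsection 4.3 deduces that a winner can estimate the potential. Subsection 4.4 uses one winner's estimate to restrict the bundle of another.

## 4.1 Ceilings

For fixed $t_{-i}$, each choice of the premiums $\beta_{-i}$ presents a menu to bidder $i$. Let $\sigma_i$ be the tuple of these $(B+1)^{n-1}$ menus. It depends only on $t_{-i}$. Since $2B(B+1)^{n-1}\le m^{21n}$, Proposition 2.4 shows that $\sigma_i$ ranges over a fixed set of at most $2^R$ tuples.

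**Definition 4.2** *For $\beta\in\mathcal B$, let $Q$ be the menu in $\sigma_i$ that corresponds to $\beta_{-i}$. For a proper bundle $S$ and an integer $\psi\ge0$, define*
$$\pi_i^\beta(S)=Q(S)+\max\{0,\ f_i(M)+\beta_i-Q(M)\},$$
$$h_i^\psi(S)=\min\{\pi_i^\beta(S):\beta\in\mathcal B,\ |\beta|>\psi\}.$$
*Let $\Psi_i$ be the least $\psi$ such that $f_i\le h_i^\psi$.*

Throughout, inequalities such as $f_i\le h$ refer to proper bundles only.

The number $\pi_i^\beta(S)$ is the value at which $S$ becomes as attractive as the better of $\emptyset$ and $M$. The *ceiling* $h_i^\psi$ is non-decreasing in $\psi$ and is infinite for $\psi\ge nB$. It is determined by $\sigma_i$ and $T_i$, because $f_i(M)$ has no noise. The *estimate* $\Psi_i$ is determined by $\sigma_i$ and $t_i$.

**Lemma 4.3 (ceilings)** *Let $t$ be typical.*

1. *If $\psi\ge\Phi$, then $f_i\le h_i^\psi$ for every bidder $i$. In particular, $\Psi_i\le\Phi$.*
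2. *If $i$ is a winner, $k\le B/2$ is a nonnegative integer and $\psi<\Phi+k$, then $f_i(x_i)\ge h_i^\psi(x_i)-k$.*

**Proof:** Suppose that $f_i(S)>\pi_i^\beta(S)$ for a proper $S$. Then at $\beta$, bidder $i$ strictly prefers $S$ to both $\emptyset$ and $M$. By Proposition 2.3 he receives a proper bundle, so nobody receives $M$. Thus $\beta$ is shared and $|\beta|\le\Phi$. This proves the first part.

For the second part, bidder $i$ receives $x_i$ at $\beta^*$, so $f_i(x_i)\ge\pi_i^{\beta^*}(x_i)$. Add $k$ to coordinate $i$ of $\beta^*$ to obtain $\beta'$. Lemma 3.4 gives $\beta'\in\mathcal B$, and $|\beta'|=\Phi+k>\psi$. The menu of bidder $i$ is unchanged, so
$$h_i^\psi(x_i)\le\pi_i^{\beta'}(x_i)\le\pi_i^{\beta^*}(x_i)+k\le f_i(x_i)+k.\qquad\square$$

## 4.2 Noise Near a Ceiling

The bound below does not depend on the number of bundles. This lets us handle exponentially many of them.

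**Lemma 4.4 (near misses)** *Fix $T_i$, a function $h$ from proper bundles to $\mathbb Z\cup\{\infty\}$, and integers $0\le k<K$ and $d\ge1$. Consider the event that $g_i\le G$, that $f_i\le h$, and that $f_i(S)\ge h(S)-k$ for at least $d$ proper bundles $S$. Its probability over $g_i$ is at most $(2(k+1)/K)^d$.*

**Proof:** When $g_i\le G$, the functions $f_i$ and $g_i$ differ by a fixed integer function. We may therefore shift $h$, replace $f_i$ by $g_i$ in the event, and drop the condition $g_i\le G$. We may assume $h\ge0$, since otherwise the event is empty. Let
$$\zeta=2(k+1)/K,\qquad q_S=\Pr[g_i(S)>h(S)],\qquad r_S=\Pr[h(S)-k\le g_i(S)\le h(S)].$$
For the geometric distribution, $q_S+r_S\le e^{(k+1)/K}q_S$. Hence $r_S\le\zeta q_S$.

Let $Y$ count the bundles with $h(S)-k\le g_i(S)\le h(S)$. By independence,
$$\mathbb E\big[\mathbf 1_{g_i\le h}\,(1+1/\zeta)^Y\big]=\prod_S(1-q_S+r_S/\zeta)\le1.$$
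By Markov's inequality, the event has probability at most $(1+1/\zeta)^{-d}\le\zeta^d$. □

## 4.3 A Winner Can Estimate the Potential

**Lemma 4.5 (estimation)** *For every bidder $a$, the probability that $t$ is typical, $a$ is a winner and $\Phi>\Psi_a+\Delta$ is at most $1/m$.*

**Proof:** Fix $t_{-a}$ and $T_a$. This fixes all the ceilings $h_a^\psi$.

If the event occurs, some multiple $\psi$ of $\Delta$ satisfies $\Psi_a\le\psi<\Phi\le nB$. Since $\psi\ge\Psi_a$, we have $f_a\le h_a^\psi$. Since $\psi<\Phi$, Lemma 4.3 gives $f_a(x_a)\ge h_a^\psi(x_a)$.

For each fixed $\psi$, Lemma 4.4 with $k=0$ and $d=1$ bounds the probability of these two conditions by $2/K$. Summing over $\psi$ gives at most $(nB/\Delta+1)\cdot2/K\le3n/m^2\le1/m$. □

## 4.4 The Lists

Fix distinct bidders $a$ and $b$, whom we call Alice and Bob. Define $X(t)=x_b(t)$ if $t$ is typical, both Alice and Bob are winners, and $\Phi\le\Psi_a+\Delta$. Otherwise define $X(t)=\bot$. Set $d=2R$ and $D=4md$.

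The next lemma is the central step. It uses the fact that Alice's menus stay the same when her type changes.

**Lemma 4.6 (few bundles)** *Fix $T_b$, the types of all bidders other than Alice and Bob, and $D$ types $t_a^1,\dots,t_a^D$ for Alice. Let $X_s=X(t_a^s,t_{-a})$. The probability over $g_b$ that $X_1,\dots,X_D$ include $d$ distinct bundles is at most $2^{-R}$.*

**Proof:** Let $h^{s,\psi}$ be Bob's ceiling $h_b^\psi$ when Alice's type is $t_a^s$. These functions do not depend on $g_b$.

For each possible tuple $\sigma$ of Alice's menus, let $\psi_s(\sigma)$ be $\Delta$ plus the estimate $\Psi_a$ computed from $t_a^s$ and $\sigma$. For each set $J$ of $d$ indices, define
$$h_{\sigma,J}=\min_{s\in J}h^{s,\psi_s(\sigma)}.$$
This is a fixed family of at most $2^R\binom Dd$ functions.

Suppose that the $X_s$, for $s\in J$, are $d$ distinct bundles. Let $\sigma=\sigma_a(t_{-a})$ be Alice's actual tuple, which is common to all $s$. For each $s\in J$, the definition of $X$ and the inequality $\Psi_a\le\Phi$ give
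$$\Phi(t_a^s,t_{-a})\le\psi_s(\sigma)\le\Phi(t_a^s,t_{-a})+\Delta.$$
Applying both parts of Lemma 4.3 to Bob, we obtain
$$f_b\le h^{s,\psi_s(\sigma)}\qquad\text{and}\qquad f_b(X_s)\ge h^{s,\psi_s(\sigma)}(X_s)-\Delta-1.$$
Consequently $f_b\le h_{\sigma,J}$, and $f_b$ is within $\Delta+1$ of $h_{\sigma,J}$ on $d$ distinct bundles. Also $g_b\le G$, since the profiles are typical.

For a fixed pair $(\sigma,J)$, Lemma 4.4 bounds the probability of this by $(2(\Delta+2)/K)^d\le(3/m^2)^d$. A union bound gives
$$2^R(eD/d)^d(3/m^2)^d=2^R(12e/m)^d\le2^{R-d}=2^{-R}.\qquad\square$$

Now define the lists by
$$L_{ab}(t_{-a})=\Big\{S:\ \Pr_{t_a}[X(t_a,t_{-a})=S]\ge\frac1{2md}\Big\}.$$
Each list has at most $2md=4mR$ members.

**Lemma 4.7 (coverage)** *The probability that $X(t)$ is a bundle outside $L_{ab}(t_{-a})$ is at most $2/m$.*

**Proof:** Let $q(t_{-a})$ be this probability conditioned on $t_{-a}$. Suppose that $q(t_{-a})\ge1/m$, and sample types for Alice independently.

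As long as fewer than $d$ bundles outside the list have appeared as values of $X$, the next sample yields a new one with probability at least $1/m-d/(2md)=1/(2m)$. The expected time to see $d$ such bundles is at most $2md$. Thus $D$ samples yield $d$ distinct bundles with probability at least $1/2$.

Averaging Lemma 4.6 over the quantities that it fixes now gives $\Pr[q(t_{-a})\ge1/m]\le2\cdot2^{-R}\le1/m$. Hence $\mathbb E[q]\le2/m$. □

**Proof of Theorem 4.1:** Exclude the atypical profiles, the events of Lemma 4.5 for all $a$, and the events of Lemma 4.7 for all $a\ne b$. Their total probability is at most $1/4+n/m+2n^2/m\le1/2$. On every remaining profile, any distinct winners $a,b$ satisfy $x_b(t)=X(t)\in L_{ab}(t_{-a})$. □

# 5 Short Lists Imply Low Welfare

We now show that (1) and Theorem 4.1 force the lists to be long. Incentives play no further role. Let
$$\lambda=\ln(c+1)+22n\ln m.$$
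Every list has at most $e^\lambda$ members, and $\lambda\ge n+1$.

We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy, in nats. The *total correlation* of $Y_1,\dots,Y_k$ is
$$\mathrm{TC}(Y)=\sum_iH(Y_i)-H(Y_1,\dots,Y_k).$$
It equals the least relative entropy of their joint law with respect to a product law. In particular, it cannot increase when each $Y_i$ is replaced by a function of $Y_i$.

## 5.1 The Winners Are Nearly Independent

Let $\mathcal E$ be the event of Theorem 4.1. By averaging, we can choose a set $N$ of bidders and fix the types outside $N$ so that the event "$\mathcal E$ holds and the set of winners is $N$" has conditional probability at least $2^{-n-1}$.

From now on $t=(t_i)_{i\in N}$. Let $\mu$ be its original product law, and let $\nu$ be $\mu$ conditioned on this event. Then $\nu$ has finite support and
$$\mathrm{KL}(\nu\|\mu)\le n+1\le\lambda.$$
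All probabilities and entropies refer to $\nu$ unless stated otherwise. Let $y_i=x_i\cap T_i$.

**Lemma 5.1** *$\mathrm{TC}((y_i)_{i\in N})\le2n^2\lambda$.*

**Proof:** Since $\mu$ is a product law, both $\mathrm{TC}(t)$ and $I(t_a;t_{-a})$ are at most $\mathrm{KL}(\nu\|\mu)\le\lambda$. The lists give $H(x_b\mid t_{-a})\le\lambda$ for $a\ne b$. As $x_b$ is a function of $t$, the chain rule gives
$$H(x_b\mid t_b)=\sum_{a\ne b}I(x_b;t_a\mid t_b,t_{<a})\le\sum_{a\ne b}I(x_b,t_{-a};t_a).$$
Each term on the right equals $I(t_{-a};t_a)+I(x_b;t_a\mid t_{-a})$, which is at most $2\lambda$. Therefore
$$\mathrm{TC}\big((t_i,x_i)_{i\in N}\big)=\mathrm{TC}(t)+\sum_bH(x_b\mid t_b)\le\lambda+2n(n-1)\lambda\le2n^2\lambda.$$
Finally, $y_i$ is a function of $(t_i,x_i)$. □

## 5.2 Predicting the Owners

Define the *owner* of item $j$ by $O_j=i$ if $j\in y_i$, and $O_j=0$ if there is no such $i$. Let $w=\frac1m\sum_j\Pr[O_j\ne0]$. By (1),
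$$w\ge(1+8\epsilon)\rho.$$
Set $\ell=3\ln(n/\epsilon)$ and $r=\lfloor\epsilon^2m/\ell\rfloor\ge\epsilon^2m/(2\ell)$.

The next lemma applies correlation rounding [3, 14]. After the owners of a few random items are revealed, most owned items have a predictable owner.

**Lemma 5.2 (prediction)** *There is a random variable $F$ with $I(t;F)\le\epsilon^2wm$, and a bidder $i_j(F)\in N$ for each item $j$, such that*
$$\frac1m\sum_j\Pr[O_j=i_j(F)]\ \ge\ w-2n\sqrt{\lambda/r}.$$

**Proof:** Draw items $j_1,\dots,j_r$ uniformly, independently of one another and of $t$. Let $F_k=(j_1,O_{j_1},\dots,j_k,O_{j_k})$.

We first bound the information revealed. Compare the law of $O_j$ with the weights $1-\rho$ on $0$ and $\rho/n$ on each bidder. Since entropy is at most cross-entropy,
$$\frac1m\sum_jH(O_j)\le w\ln(n/\rho)+2\rho\le w\ell.$$
Thus $I(t;F_k)\le rw\ell\le\epsilon^2wm$ for every $k\le r$.

Let $\tau_j(F_k)$ be the total correlation of the indicators $(\mathbf 1[O_j=i])_{i\in N}$, given the value of $F_k$. Restrict each $y_i$ to the sampled items and expand the entropies by the chain rule. Conditioning each bidder's indicator on all earlier owners only decreases its entropy. Hence Lemma 5.1 gives
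$$2n^2\lambda\ \ge\ \sum_{k=0}^{r-1}\mathbb E\Big[\frac1m\sum_j\tau_j(F_k)\Big].$$
Choose $k$ whose summand is at most $2n^2\lambda/r$, and let $F=F_k$.

Fix $j$ and a value of $F$. Write $q_i=\Pr[O_j=i\mid F]$ for $i\in N$, and $s=\sum_iq_i$. Let $i_j(F)$ maximize $q_i$, and call the maximum $q^*$. Define
$$\varphi(q)=q+(1-q)\ln(1-q)=\sum_{e\ge2}\frac{q^e}{e(e-1)}.$$
Direct computation gives $\tau_j(F)=\varphi(s)-\sum_i\varphi(q_i)$. Since $s^e\ge\sum_iq_i^e$ for every integer $e\ge2$,
$$\tau_j(F)\ge\frac{s^2-\sum_iq_i^2}2\ge\frac{s(s-q^*)}2\ge\frac{(s-q^*)^2}2.$$
By Cauchy–Schwarz, the average of $s-q^*$ over $j$ and $F$ is at most $2n\sqrt{\lambda/r}$. The average of $s$ is $w$, and the lemma follows. □

A partition of the items that is chosen with so little information cannot match the sets $T_i$ well.

**Lemma 5.3** *$\frac1m\sum_j\Pr[O_j=i_j(F)]\le(1+2\epsilon)\rho+\epsilon w$.*

**Proof:** Let $Y$ count the items $j$ with $j\in T_{i_j(F)}$. This includes every item with $O_j=i_j(F)$.

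Fix a value of $F$. With the bidders $i_j(F)$ held fixed, $Y$ is binomial with parameters $m$ and $\rho$ under $\mu$. So
$$\ln\mathbb E_\mu e^{\epsilon Y}\le\rho m(e^\epsilon-1)\le\epsilon(1+\epsilon)\rho m.$$
Let $\nu_F$ be the law of $t$ given $F$. The variational inequality for relative entropy states that
$$\epsilon\,\mathbb E_{\nu_F}Y\le\ln\mathbb E_\mu e^{\epsilon Y}+\mathrm{KL}(\nu_F\|\mu).$$
The last term has average $I(t;F)+\mathrm{KL}(\nu\|\mu)\le\epsilon^2wm+n+1$. Hence
$$\mathbb EY\le(1+\epsilon)\rho m+\epsilon wm+(n+1)/\epsilon.$$
Our assumption on $m$ gives $(n+1)/\epsilon\le\epsilon\rho m$. □

## 5.3 Concluding the Lower Bound

**Proof of Theorem 3.1:** Lemmas 5.2 and 5.3 give
$$2n\sqrt{\lambda/r}\ \ge\ (1-\epsilon)w-(1+2\epsilon)\rho\ \ge\ (5\epsilon-8\epsilon^2)\rho\ \ge\ 4\epsilon\rho.$$
Substituting $\rho=\epsilon/n$ and the bound on $r$, we get
$$\ln(c+1)+22n\ln m=\lambda\ \ge\ \frac{4\epsilon^4r}{n^4}\ \ge\ \frac{2\epsilon^6m}{3n^4\ln(n/\epsilon)}.$$
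For $C\ge132$, the term $22n\ln m$ is at most a quarter of the right-hand side. The theorem follows. □

The first theorem of the introduction is the case $\epsilon=\delta/(10n)$, where we may assume $\delta<1$. The second follows from Proposition 2.2 and the next corollary.

**Corollary 5.4** *There is a constant $\gamma>0$ such that the following holds for large $m$. Let $n_0=\lfloor\gamma(m/\ln^2m)^{1/5}\rfloor$. Every deterministic truthful $(n_0/2)$-approximation mechanism for $n\ge n_0$ bidders in $\mathcal N$ uses $2^{\Omega(m^{1/5})}$ bits.*

**Proof:** Give all but $n_0$ bidders the zero valuation, and discard the items they receive. This preserves truthfulness and the approximation ratio. For small enough $\gamma$, Theorem 3.1 applies with $n_0$ bidders and $\epsilon=1/20$. It gives $\ln(c+1)=\Omega(n_0\ln m)=\Omega(m^{1/5})$. □

# A Appendix for Section 2

## A.1 Proof of Proposition 2.2

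An optimal allocation either gives $M$ to one bidder or collects no premium. So it suffices to compete with the best grand-bundle allocation and with the optimum for the submodular parts $f_i$.

For the first part, run the greedy 2-approximation of [10] on the $f_i$. Return the better of its output and the best grand-bundle allocation. On $\mathcal N$, each bidder instead sends $v_i(M)$ and the valuation $u_i$ of Definition 2.1, using $O(m^2)$ bits. Find an optimal allocation for the $u_i$, and choose it if its welfare under the $u_i$ exceeds $\max_iv_i(M)$. Otherwise choose the best grand-bundle allocation. The ratio is $1+1/m$.

For the second part, we use the universally truthful, polynomial-communication $O((\log\log m)^2)$-approximation for submodular bidders of [1]. With probability $1/2$, sell $M$ in a second-price auction. Otherwise discard a uniformly random item and run that mechanism on the remaining items, where all valuations are submodular. A submodular $f$ satisfies $\sum_{j\in S}(f(S)-f(S-j))\le f(S)$, so discarding the item loses at most a $1/m$ fraction of the submodular optimum in expectation.

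For the third part, consider the allocations that either give $M$ to one bidder or give each bidder at most one item. For submodular valuations, this range contains an $O(\sqrt m)$-approximation [6]. It also contains every grand-bundle allocation, and the best of these is an $n$-approximation. VCG over this range needs only the values of singletons and of $M$. □

## A.2 Proof of Proposition 2.3

Let $S$ be the bundle received. Then $P(S)\le v_i(S)<Z$, so $Q(S)=\lfloor P(S)\rfloor$ and $v_i(S)-Q(S)\ge0$. A bundle $S'$ with $Q(S')=Z$ has $v_i(S')-Q(S')<0$. Every other $S'$ satisfies
$$v_i(S')-Q(S')<v_i(S')-P(S')+1\le v_i(S)-Q(S)+1.$$
Both ends are integers, so $v_i(S')-Q(S')\le v_i(S)-Q(S)$. □

## A.3 Proof of Proposition 2.4

We follow the probing and cut-and-paste argument of [4]. A menu is determined by the families $\{S:P(S)\ge k\}$ for $k=1,\dots,Z$. It suffices to fix $k$ and show that at most $2^{c+1}$ such families occur.

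Each such family $\mathcal U$ is closed upward and does not contain $\emptyset$. Define
$$\eta(S)=2^{m-|S|}\,\mathbf 1[S\notin\mathcal U],\qquad z_{\mathcal U}(S)=mZ2^m\,\mathbf 1[S\ne\emptyset]+Z(2^m-\eta(S)).$$
The function $\eta$ is non-increasing. It also satisfies $\eta(S)\ge\eta(S+j)+\eta(S+j')$ for distinct $j,j'\notin S$. Indeed, all three terms vanish if $S\in\mathcal U$, and otherwise each term on the right is at most $\eta(S)/2$.

Hence $z_{\mathcal U}$ is a submodular valuation. It is within a factor $1+1/m$ of its first term, which is unit-demand, so $z_{\mathcal U}\in\mathcal N$. It equals $z^*=(m+1)Z2^m$ on $\mathcal U$ and is at most $z^*-Z$ elsewhere.

Given $v_{-i}$ with family $\mathcal U$, run the protocol on $(z_{\mathcal U},v_{-i})$. Define the *signature* of $v_{-i}$ to be the transcript, together with one bit recording whether the bundle of bidder $i$ lies in $\mathcal U$. There are at most $2^{c+1}$ signatures.

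Suppose that $v_{-i}$ and $v'_{-i}$ have the same signature but different families $\mathcal U$ and $\mathcal U'$. Without loss of generality, some bundle $S_0$ lies in $\mathcal U\setminus\mathcal U'$. By the rectangle property of protocols, the common transcript is also the transcript on $(z_{\mathcal U},v'_{-i})$. Let $S$ be the bundle that it gives to bidder $i$, and let $P'$ be the prices presented by $v'_{-i}$.

Then $S$ maximizes $z_{\mathcal U}-P'$, and
$$z_{\mathcal U}(S_0)-P'(S_0)>z^*-k\ge z^*-Z.$$
It follows that $S\in\mathcal U$ and $P'(S)\le P'(S_0)<k$. Thus $S\in\mathcal U\setminus\mathcal U'$, and the last bits of the two signatures differ. This is a contradiction. □

# B Appendix for Section 3

## B.1 Proof of Lemma 3.3

Adding an item increases $f_i$ by at least $U-G(m-1)-G>0$, so $f_i$ is monotone. In the inequality that defines submodularity, the term $G|S|(m-|S|)$ provides a slack of $2G$, and the truncated noise uses up at most $2G$. So $f_i$ is submodular.

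Let $u_i(S)=W|S\cap T_i|+U|S|$, which is additive. Then
$$0\le f_i(S)-u_i(S)\le Gm|S|=U|S|/m\le u_i(S)/m.$$
For any allocation, the terms other than $W|x_i\cap T_i|$ sum to at most $2Um\le W$. In particular, $f_i^\beta(M)\le W(m+1)+B<Z<4^m$. This proves the first two assertions.

Some noise value exceeds $G$ with probability at most $n2^me^{-m^2}$. By Chebyshev's inequality, some $|T_i|$ exceeds $(1+\epsilon)\rho m$ with probability at most $n/(\epsilon^2\rho m)$.

Finally, $|\bigcup_iT_i|$ has mean at least $(\epsilon-\epsilon^2/2)m$ and variance at most $\epsilon m$. It therefore falls below $(1-\epsilon)\epsilon m=(1-\epsilon)n\rho m$ with probability at most $4/(\epsilon^3m)$. Under the hypothesis of Theorem 3.1, these three probabilities sum to at most $1/4$. □
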